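# ON THE DENSITY OF BINARY FORMS ORDERED BY DISCRIMINANT

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We count classes of integral binary forms of degree $d$ with Galois group $S_d$ by discriminant. For $d\ge 26$ we prove a two-term formula of Shintani's type under an explicit bound on the closeness of the roots. We also show that Vojta's conjecture implies this bound outside a hypersurface.

**Table of contents.**

Introduction
§1 Basic definitions
§2 Estimates of successive minima
§3 Clusters of roots
§4 Contributions from forms with close roots
§5 Contributions from the cusp
§6 A consequence of Vojta's conjecture
§7 The main statement

## Introduction

Shintani showed that the number of classes of irreducible integral binary cubic forms with discriminant up to $X$ has two main terms, of orders $X$ and $X^{5/6}$ [shintania], [shintanib]. In degree $d\ge4$ the space of binary forms is not prehomogeneous. Yukie [yukie] attached a zeta function to it and found some of its poles, among them $s=d+1$ and $s=d+1-\frac2d$. He left open the problem of obtaining density theorems for the orbits.

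Such theorems are now known for orderings which bound all the invariants. Bhargava–Shankar [bs] treated $d=4$, Shankar–Taniguchi [st] found the secondary term in that case, and Bhargava–Yang [by] counted forms of any degree by the Julia invariant.

Shintani's own ordering, by the discriminant $\Delta$, makes sense in every degree by the finiteness theorem of Birch–Merriman [bm]. It is harder, because a form with close roots can have huge invariants and a small discriminant. A lower bound of the expected order $X^{\frac12+\frac1{d-1}}$ is known (see [bsw]), as are lower bounds for polynomials with small discriminant [bbg]. We know of no asymptotic formula for $d\ge5$, even a conditional one. The closest results concern elliptic curves. After work of Shankar–Shankar–Wang [ssw] and others, Chan–Koymans [ck] counted them by discriminant in a range which contains the one predicted by Hall's conjecture.

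In this paper we do the same for binary forms of every large degree, and we also obtain the secondary term. We measure the closeness of the roots by an invariant $P(f)$, defined in (1.1). Our main result is Theorem (7.1). It says that for $d\ge26$ the number of classes with Galois group $S_d$, $|\Delta|\le X$ and $P\le|\Delta|^\tau$ is
$$c_1X^{\frac12+\frac1{d-1}}+c_2X^{\frac12+\frac1d}+O\big(X^{\frac12+\frac1d-\eta}\big),\qquad c_1>0>c_2 .$$
This holds unconditionally for $\tau$ below an explicit constant, which is larger than $\frac{d-1}{d-3}$ and tends to $\frac98$. Vojta's conjecture implies $P\ll|\Delta|^{\frac{d-1}{d-3}+\epsilon}$ outside a hypersurface. So under that conjecture the formula counts all the classes outside a hypersurface. Multiplied by $\deg\Delta=2d-2$, the two exponents are the two poles of Yukie mentioned above. Theorem (7.2) gives the leading term for every $d\ge4$.

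The main step is an upper bound for forms with close roots. We group forms by the approximate positions of their roots, and evaluate all the members of a group at the roots of one member $f$. This gives small elements of a lattice in the number field of $f$, and there are few of these. The argument imitates the way families of singular curves on a surface are bounded by means of the normal bundle. The lattice estimate adapts bounds of Frączyk–Harcos–Maga [fhm] for ideals of maximal orders. Cutting a thin region into pieces and treating each by lattice methods is an idea of Elkies [elkies]. The averaging and slicing in §§1,5 follow Bhargava and Bhargava–Shankar–Tsimerman [bst].

We cannot remove the condition on $P$ unconditionally. For $d\le24$ our range does not reach Vojta's bound.

## §1 Basic definitions

We fix $d\ge4$. Let $V$ be the space of forms $f(v)=x_0v_1^d+\cdots+x_dv_2^d$, with the Euclidean norm and Lebesgue measure in $(x_0,\dots,x_d)$. Put $G=\mathrm{SL}(2,\mathbb R)$, $\Gamma=\mathrm{SL}(2,\mathbb Z)$, $K=\mathrm{SO}(2)$ and $(gf)(v)=f(vg)$.

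We call $f\in V_{\mathbb Z}$ *generic* if it is irreducible with Galois group $S_d$, and *primitive* if its content is 1. An element of $\Gamma$ which fixes a generic form permutes its roots compatibly with $S_d$, so it fixes all of them. Hence the stabilizer has order $e$, where $e=2$ for even $d$ and $e=1$ for odd $d$.

Write $f(v)=\prod_{i=1}^d\det(v,\xi_i)$ with $\xi_i\in\mathbb C^2$. We call the $\xi_i$ *root vectors*. Those of $gf$ are $\xi_ig^{-1}$. Put
$$[ij]=|\det(\xi_i,\xi_j)|,\qquad \delta_{ij}=\frac{[ij]}{\|\xi_i\|\,\|\xi_j\|},\qquad M(f)=\prod_i\|\xi_i\|.$$
Then $|\Delta(f)|=\prod_{i\ne j}[ij]$ and $M(f)\asymp\|f\|$. The number $\delta_{ij}\le1$ is the chordal distance between two roots in $\mathbb P^1(\mathbb C)$.

**Definition (1.1)** *If $\Delta(f)\neq0$, we define*
$$P(f)=\prod_{i=1}^d\ \max_{j,k\ne i}\frac{[jk]}{[ij][ik]},\qquad \Psi(f)=P(f)\,|\Delta(f)|^{\frac1{d-1}}.$$

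These are $G$-invariant and independent of the choice of the $\xi_i$. The function $\Psi$ is homogeneous of degree 0. Replacing each maximum by a geometric mean shows that $\Psi\ge1$.

We use the constants
$$\kappa_1=\frac12+\frac1{d-1},\quad \kappa_2=\frac12+\frac1d,\quad c=\frac{d-3}{2(d-2)},\quad k_m=\frac{m(d-m)}{d-1}.$$
Note that $1/k_2=1-c$. Let $m_0=[\frac d4]$ and $\mu=m_0(d-2m_0-2)$, so that $\frac{d(d-4)}8\le\mu\le\frac{(d-2)^2}8$. We define
$$\tau_1=1+\frac{(d-2)\mu-4d}{d^2(d-1)},\qquad \tau_2=1+\frac{(d-2)\mu-8(d-1)}{d^2(d-1)} .$$

We fix the following data:

- a non-empty union $U$ of connected components of $\{f\in V_{\mathbb R}\mid\Delta\ne0\}$;
- a non-zero homogeneous $G$-invariant polynomial $F$, possibly constant;
- numbers $C\ge1$ and $\tau\ge0$.

Implied constants may depend on these data and on $d$.

**Definition (1.2)** *A generic form $f\in U$ is admissible if $F(f)\neq0$ and $P(f)\le C|\Delta(f)|^\tau$. We denote by $N(X)$ the number of $\Gamma$-classes of admissible forms with $|\Delta|\le X$.*

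If $f$ is real and $\Delta(f)\neq0$, the function $g\mapsto M(gf)$ attains its minimum on exactly one coset $Kg$ [sc, §5]. Let $V^{\min}$ be the set of $f$ for which this coset is $K$. Let $\Omega\subset G$ be the set of elements of operator norm at most 2, and put $\mathcal B=\Omega V^{\min}$. This is a $K$-stable semialgebraic cone. For every $f$ with $\Delta\ne0$, the set $\{g\mid gf\in\mathcal B\}$ is a right translate of $\Omega$.

For $z=(u,y)$ put
$$g_z=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad dz=\frac{du\,dy}{y^2}.$$
We use the Haar measure $dk\,dz$ for $g=kg_z$, where $K$ has volume 1. Let $\omega$ be the volume of $\Omega$, and let $\mathcal F=\{|u|\le\frac12,\ u^2+y^2\ge1\}$. By unfolding, any $\Gamma$-stable set $\mathcal S$ of generic forms satisfies

$$\#(\Gamma\backslash\mathcal S)=\frac e{2\omega}\int_{\mathcal F}\#\{f\in\mathcal S\mid g_zf\in\mathcal B\}\,dz. \tag{1.3}$$

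In the same way, any $G$-invariant function $w\ge0$ on $U$ satisfies

$$\int_{\Gamma\backslash U}w\,df=\frac e{2\omega}\cdot\frac\pi3\int_{\mathcal B\cap U}w\,df. \tag{1.4}$$

## §2 Estimates of successive minima

In this section we bound the number of integral forms which are small at the roots of a given form $f$.

For $h_1,\dots,h_m\in V$ and $J\subset\{1,\dots,d\}$ with $|J|=m$, put $D_J=\det(h_j(\xi_i))_{i\in J,\,j\le m}$.

**Lemma (2.1)**
*(1) If $m=d$, then $|D_J|=|\Delta(f)|^{\frac12}|\det(f,h_1,\dots,h_d)|$.*
*(2) Suppose $f$ is generic, and $h_1,\dots,h_m\in V_{\mathbb Z}$ are linearly independent modulo $\mathbb Qf$. Then*
$$\prod_{|J|=m}|D_J|\ge|\Delta(f)|^{\frac12\binom{d-2}{m-2}},$$
*where the binomial coefficient is 0 if $m=1$.*

*Proof.* We may assume that $x_0\ne0$ and $\xi_i=x_0^{1/d}(\theta_i,1)$. Then $h(\xi_i)=x_0h(\theta_i,1)$ and $|\Delta|^{1/2}=|x_0|^{d-1}\prod_{i<j}|\theta_i-\theta_j|$. For (1), subtract multiples of $f$ to remove the first coefficient of each $h_j$, and apply Vandermonde's formula.

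For (2), put
$$D'_J=\det(h_j(\theta_i,1))_{i\in J,\,j\le m}\Big/\prod_{i<i'\in J}(\theta_i-\theta_{i'}).$$
This is an integral symmetric polynomial in the $\theta_i$ with $i\in J$, of degree at most $d-m+1$ in each. So $\prod_JD'_J$ is symmetric in all the $\theta_i$, of degree at most $n=(d-m+1)\binom{d-1}{m-1}$ in each. Hence $x_0^n\prod_JD_J'\in\mathbb Z$.

The matrix $(h_j(\theta_i,1))$ has rank $m$, so some $D_J'$ is non-zero. The Galois group permutes the $D'_J$ transitively, so none is zero. Finally $m\binom dm-(d-1)\binom{d-2}{m-2}=n$, which gives
$$\prod_J|D_J|=\Big|x_0^n\prod_JD'_J\Big|\cdot|\Delta|^{\frac12\binom{d-2}{m-2}}.\qquad\square$$

**Proposition (2.2)** *Let $f$ be generic with content $k$. Let $B_1,\dots,B_d>0$ and $R=\prod B_i$. The number of $h\in V_{\mathbb Z}/\mathbb Zf$ with $|h(\xi_i)|\le B_i$ for all $i$ is*
$$\ll k+\max_{1\le m\le d}R^{\frac md}\,|\Delta(f)|^{-\frac{m(m-1)}{2d(d-1)}}.$$

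*Proof.* First let $k=1$. Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of the lattice $V_{\mathbb Z}/\mathbb Zf$ for the norm $\max_i|h(\xi_i)|/B_i$. Let $m$ be the number of minima which are at most 1. The count is $\ll(\lambda_1\cdots\lambda_m)^{-1}$ by [bhw].

If $m\ge1$, choose independent $h_j$ of norm $\lambda_j$. Then $|D_J|\le m!\,\lambda_1\cdots\lambda_m\prod_{i\in J}B_i$. By (2.1)(2),
$$(\lambda_1\cdots\lambda_m)^{\binom dm}R^{\binom{d-1}{m-1}}\gg|\Delta|^{\frac12\binom{d-2}{m-2}}.$$
Taking the $\binom dm$-th root gives the bound.

For general $k$, apply this to $f/k$. This replaces $R$ by $k^{-d}R$ and $\Delta$ by $k^{2-2d}\Delta$, and the count has to be multiplied by $k$. The $m$-th term acquires the factor $k^{(m-1)(m/d-1)}\le1$. $\square$

## §3 Clusters of roots

In this section we divide $\mathcal B$ into pieces to which (2.2) can be applied.

**Lemma (3.1)** *If $f\in\mathcal B$, every set of more than $\frac d2$ roots of $f$ has diameter $\gg1$.*

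*Proof.* Elements of $\Omega$ change distances by bounded factors, so we may assume that $f\in V^{\min}$. Suppose that such a set $I$ has diameter $\epsilon$. It meets its complex conjugate, so it lies within $O(\epsilon)$ of a real point. After applying an element of $K$, we may assume that this point is $(1:0)$.

Multiply all the $\xi_i$ by $\mathrm{diag}(\epsilon^{1/2},\epsilon^{-1/2})$. The norm of $\xi_i$ is multiplied by $O(\epsilon^{1/2})$ for $i\in I$, and by at most $\epsilon^{-1/2}$ otherwise. So $M(f)$ is multiplied by $O(\epsilon^{1/2})$. By minimality, $\epsilon\gg1$. $\square$

For each integer $t\ge0$, join $i$ and $j$ if $\delta_{ij}\le2^{-t}$. A *cluster* is a set $I$ with $|I|\ge2$ which is a connected component of this graph for some $t$. The values of $t$ for which this happens form an interval $p_I<t\le q_I$. We put $\ell_I=q_I-p_I$ and $L_m=\sum_{|I|=m}\ell_I$.

The clusters form a rooted tree with at most $d-1$ vertices, and $p_I=q_{I'}$ if $I'$ is the parent of $I$. If $I$ is the smallest cluster containing $i\ne j$, then $\delta_{ij}\asymp2^{-q_I}$. Hence, with $\delta_i=\min_{j\ne i}\delta_{ij}$,
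$$\prod_{i\ne j}\delta_{ij}\asymp2^{-\sum m(m-1)L_m},\qquad\prod_i\delta_i\asymp2^{-\sum mL_m}.$$

The *type* of $f$ consists of its clusters, the numbers $\ell_I$, and the action of complex conjugation on the indices. By (3.1), $L_m\ll1$ for $m>\frac d2$ if $f\in\mathcal B$. From now on, sums over $m$ run over $2\le m\le\frac d2$. We put $L=\sum L_m$, and for $Y>0$, $T\ge1$ we define
$$\mathcal B(Y,T)=\{f\in\mathcal B\mid Y/2<|\Delta(f)|\le Y,\ T\le\Psi(f)<2T\}.$$

**Lemma (3.2)** *For $f\in\mathcal B(Y,T)$ we have*
$$P(f)\asymp M(f)^{-2}\prod_i\delta_i^{-1},\qquad T\asymp2^{\sum k_mL_m},\qquad M(f)^{2d-2}\asymp Y\,2^{\sum m(m-1)L_m}.$$
*In particular $Y^{\frac1{2d-2}}\ll M(f)\ll Y^{\frac1{2d-2}}T^{\frac12}$, and only $O((\log2T)^d)$ types occur.*

*Proof.* The triangle inequality gives $\delta_{jk}/(\delta_{ij}\delta_{ik})\le2/\delta_i$. Conversely, choose $j$ with $\delta_{ij}=\delta_i$. By (3.1) there is $k\ne i$ with $\delta_{jk}\gg1$, and then the quotient is $\gg1/\delta_i$. This proves the first formula.

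The other two follow from $|\Delta|=M^{2d-2}\prod_{i\neq j}\delta_{ij}$ and $k_m=m-\frac{m(m-1)}{d-1}$. The last assertions follow from $m(m-1)\le(d-1)k_m$ and $\ell_I\ll\log2T$. $\square$

**Proposition (3.3)** *Fix a type, and let $0\le\sigma\le L_2$. The forms of this type in $\mathcal B(Y,T)$ can be divided into $O(2^{L-\sigma})$ cells with the following property. For each $f$ in a cell there are numbers $B_i$ with*
$$\prod_iB_i\asymp2^{4\sigma}Y^{\frac d{d-1}}T^{-1},\qquad B_i\gg\|\xi_i\|^d\,Y^{\frac1{2d-2}}T^{-2},$$
*such that every $h$ in the cell satisfies $\|h\|\ll\|f\|$ and $|h(\xi_i)|\le B_i$. Here the $\xi_i$ are the root vectors of $f$.*

*Proof.* Put $\sigma_I=\sigma\ell_I/L_2$ if $|I|=2$, and $\sigma_I=0$ otherwise. Going down the tree, we choose for each cluster $I$ a disc of radius $O(2^{\sigma_I-q_I})$ which contains its roots. The discs are taken from fixed coverings of the sphere with bounded overlap.

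The disc of the parent confines the roots of $I$ to a disc of radius $O(2^{-p_I})$. If $I=\bar I$, these roots lie within $O(2^{-q_I})$ of the real circle, so there are $O(2^{\ell_I-\sigma_I})$ choices. If $I\ne\bar I$, there are $O(4^{\ell_I-\sigma_I})$ choices for $I$, and we take the conjugate disc for $\bar I$. In total there are $O(2^{L-\sigma})$ choices, and these define the cells.

Let $I$ be the smallest cluster containing $i$, and put $r_i=2^{\sigma_I-q_I}\asymp2^{\sigma_I}\delta_i$. If $f,h$ lie in one cell, their $i$-th roots are within $O(r_i)$ of each other. Also $M(h)\asymp M(f)$ by (3.2). So we may take $B_i$ to be a constant multiple of
$$\|\xi_i\|^dM(f)\prod_{j=1}^d(\delta_{ij}+r_i+r_j).$$

If $i,j$ both lie in a cluster $I$ of size 2, the factor with indices $(i,j)$ is $\asymp2^{\sigma_I}\delta_i$. There are four such ordered pairs for each $I$. Every other factor is $\asymp\delta_{ij}$ if $i\ne j$, and $\asymp\delta_i$ if $i=j$. Therefore
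$$\prod_iB_i\asymp2^{4\sigma}M^{2d}\prod_i\delta_i\prod_{i\ne j}\delta_{ij}\asymp2^{4\sigma}\frac{|\Delta|}{P}=2^{4\sigma}\frac{|\Delta|^{\frac d{d-1}}}{\Psi}.$$
Finally, $\delta_i\prod_{j\ne i}\delta_{ij}\gg2^{-\sum mL_m}\gg T^{-2}$, because $m\le2k_m$. $\square$

**Corollary (3.4)** *The set $\mathcal B(Y,T)$ is covered by convex bodies, symmetric about 0, of total volume $\ll Y^{\kappa_1}T^{-c}(\log2T)^d$. Each of them contains a ball about 0 of radius $\gg Y^{\frac1{2d-2}}T^{-2}$.*

*Proof.* Take $\sigma=0$ and choose one $f$ in each cell. The inequalities for $h$ in (3.3) define a symmetric convex body, and it contains a ball of the stated radius. Its volume is $\ll\sup|\det(f,h_1,\dots,h_d)|$, where the $h_j$ run over the body. By (2.1)(1) this is $\ll Y^{-1/2}\prod B_i\asymp Y^{\kappa_1}T^{-1}$. Each type has $O(2^L)$ cells, and $2^L\ll T^{1/k_2}=T^{1-c}$. $\square$

## §4 Contributions from forms with close roots

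In this section we prove the main upper bound. It is uniform in $g$, so it holds throughout the cusp.

**Proposition (4.1)** *Let $\tau<\tau_1$ and $0<c'<c$. There is $\beta<\kappa_1$ with the following property. For all $g\in G$, $Y\ge2$ and $T_0\ge1$, the number of primitive admissible $f$ with*
$$gf\in\mathcal B,\qquad Y/2<|\Delta(f)|\le Y,\qquad\Psi(f)\ge T_0$$
*is $\ll Y^{\kappa_1}T_0^{-c'}+Y^\beta$.*

*If $d\ge26$ and $\tau<\tau_2$, we can take $\beta<\kappa_2$ and omit the word "primitive".*

*Proof.* Admissibility gives $\Psi\ll Y^{\tau+\frac1{d-1}}$. We sum over dyadic $T\ge T_0$ and over types, and absorb powers of $\log Y$ by increasing $\beta$. So it suffices to prove the bound $Y^{\kappa_1}T^{-c}+Y^\beta$ for the forms with $gf\in\mathcal B(Y,T)$ of one type.

Define $l_m$, $l$, $s$ by $Y^{l_m}=2^{L_m}$, $Y^l=2^L$, $Y^s=2^\sigma$, and put $\psi=\sum k_ml_m$. Then $T\asymp Y^\psi$ and $l\le(1-c)\psi$.

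Suppose a cell contains $gf$, where $f$ is primitive and generic. Let $\xi_i$ be the root vectors of $f$, and let $h\in V_{\mathbb Z}$ be such that $gh$ lies in the same cell. Then $|h(\xi_i)|=|(gh)(\xi_ig^{-1})|\le B_i$. Since $\|gh\|\ll\|gf\|$, each class modulo $\mathbb Zf$ contains $O(1)$ such $h$. By (2.2) and (3.3), for any $0\le s\le l_2$, the number of forms of our type is

$$\ll Y^{\,l-s+\nu(r)},\qquad r=\frac d{d-1}-\psi+4s, \tag{4.2}$$

where
$$\nu(r)=\max_{0\le m\le d}\frac md\Big(r-\frac{m-1}{2(d-1)}\Big).$$

The function $\nu$ is convex and non-decreasing, and $\nu(r)=r-\frac12$ for $r\ge1$. Put
$$r_0=\frac{m_0}{d-1},\qquad\nu_0=\nu(r_0)=\frac{m_0(m_0+1)}{2d(d-1)},\qquad\psi_0=\frac d{d-1}-r_0 .$$

If $Y$ is bounded, so is (4.2). So after increasing $\tau$ slightly we may assume that $\psi\le\psi_1=\tau+\frac1{d-1}$. Define
$$\varphi(\psi)=(1-c)\psi+\nu\Big(\frac d{d-1}-\psi\Big),\qquad\varphi_1(\psi)=(1-c)\psi-\frac{\psi-\psi_0}4+\nu_0 .$$
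Then $\varphi(\psi_0)=\varphi_1(\psi_0)$. A direct computation gives

$$\varphi_1\Big(t+\frac1{d-1}\Big)=\kappa_i+\frac{d}{4(d-2)}(t-\tau_i)\qquad(i=1,2). \tag{4.3}$$

We now choose $s$, distinguishing three cases.

(i) Suppose $\psi\le\psi_0$. We take $s=0$, and the exponent in (4.2) is at most $\varphi(\psi)$. For $\psi\le\frac1{d-1}$ we have $\varphi(\psi)=\kappa_1-c\psi$, which gives the term $Y^{\kappa_1}T^{-c}$.

On $[\frac1{d-1},\psi_0]$ we use the convexity of $\varphi$. Its value at the left end is $\kappa_1-\frac c{d-1}$. This is less than $\kappa_1$, and less than $\kappa_2$ if $d\ge5$. Its value at the right end is given by (4.3) with $t=1-r_0$.

We have $1-r_0\le1-\frac4{d(d-1)}\le\tau_1$, and $1-r_0=\tau_1$ only for $d=4$. In that case $\psi_1<\psi_0$. So $\varphi$ is bounded by a constant less than $\kappa_1$ on $[\frac1{d-1},\min(\psi_0,\psi_1)]$. For $d\ge26$ we have $1-r_0<1<\tau_2$, so the constant is less than $\kappa_2$.

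(ii) Suppose $\psi>\psi_0$ and $l_2\ge\frac14(\psi-\psi_0)$. We take $s=\frac14(\psi-\psi_0)$, so that $r=r_0$. The exponent is at most $\varphi_1(\psi)\le\varphi_1(\psi_1)$. By (4.3), this is less than $\kappa_i$ if $\tau<\tau_i$.

(iii) Suppose $\psi>\psi_0$ and $l_2<\frac14(\psi-\psi_0)$. We take $s=l_2$, so that $r<r_0$. The exponent is at most $l-l_2+\nu_0$. For $d=4,5$ we have $l=l_2$ and $\nu_0\le\frac1{12}$.

For $d\ge6$ we have $l-l_2\le\psi/k_3$, so the exponent is at most
$$\frac{(d-1)\tau_1+1}{3(d-3)}+\nu_0\ \le\ \frac{9d-4}{24(d-3)}+\frac{d+4}{32(d-1)}.$$
Here we used $(d-2)\mu\le\frac18(d-2)^3\le\frac18d^2(d-4)$. The left side is less than $0.66$ for $d=6$ and less than $0.59$ for $d=7$, so it is less than $\kappa_1$ in both cases. The right side is less than $\kappa_1$ when $9d^2-47d-124>0$, which holds for $d\ge8$. It is less than $\frac12$ for $d\ge26$.

It remains to allow non-primitive forms when $d\ge26$. The extra term in (2.2) is $k\le Y^{\frac1{2d-2}}$. This is at most $Y^{\nu_0}$, because $m_0(m_0+1)\ge d$. In each of the three cases we bounded $\nu(r)$ by a number which is at least $\nu_0$, so nothing changes. $\square$

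## §5 Contributions from the cusp

In this section we evaluate the integral (1.3). We assume that $d\ge26$ and $\tau<\tau_2$. In particular $c>\frac25$. Put
$$\mathcal R=\{f\in\mathcal B\cap U\mid\tfrac12<|\Delta(f)|\le1\},\qquad\mathcal R_T=\{f\in\mathcal R\mid\Psi(f)<T\}.$$
The sets $\mathcal R_T$ are bounded and form a semialgebraic family. For $E\subset V_{\mathbb R}$ and $t>0$, we define
$$\Sigma(E,t)=t\sum_{a\in\mathbb Z\setminus\{0\}}\mathrm{vol}_d(E\cap\{x_0=at\}).$$

If $E$ is convex and symmetric, the volume of the slice is a non-increasing function of $|x_0|$ by Brunn's theorem. So $\Sigma(E,t)\le\mathrm{vol}(E)$ for such $E$. By (3.4), for all $T\ge1$ and $t>0$,

$$\mathrm{vol}(\mathcal R\setminus\mathcal R_T)\ll T^{-\frac25},\qquad\Sigma(\mathcal R\setminus\mathcal R_T,t)\ll T^{-\frac25}. \tag{5.1}$$

Since $\mathcal R_1$ is empty, $\mathrm{vol}(\mathcal R)$ is finite and $\Sigma(\mathcal R,t)$ is bounded.

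**Lemma (5.2)** *For $t\le1$ we have $\Sigma(\mathcal R,t)=\mathrm{vol}(\mathcal R)+O(t^{1/6})$. Moreover*
$$\int_0^\infty\big(\Sigma(\mathcal R,t)-\mathrm{vol}(\mathcal R)\big)\,t^{-\frac2d}\,\frac{dt}t=\zeta\Big(1-\frac2d\Big)\int_{\mathcal R}|x_0|^{-\frac2d}\,df,$$
*and both integrals converge absolutely.*

*Proof.* Suppose a convex body contains a ball of radius $\rho$. Then its projection along the $x_0$-axis has volume at most $O(1/\rho)$ times the volume of the body. By (3.4), the projection of $\mathcal R_T$ has volume $\ll T^2$.

Each line parallel to this axis meets $\mathcal R_T$ in $O(1)$ intervals. So $\Sigma(\mathcal R_T,t)=\mathrm{vol}(\mathcal R_T)+O(tT^2)$. We take $T=t^{-5/12}$ and use (5.1). This gives the first assertion. The same argument gives $\mathrm{vol}\{f\in\mathcal R\mid|x_0|\le t\}\ll t^{1/6}$.

On $\mathcal R$ we have $|x_0|\ll\Psi^{1/2}$ by (3.2). It follows that $I(s)=\int_{\mathcal R}|x_0|^sdf$ is holomorphic for $-\frac16<\mathrm{Re}(s)<\frac12$. For $0<\mathrm{Re}(s)<\frac12$, termwise integration gives
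$$\zeta(1+s)I(s)=\int_0^1(\Sigma(\mathcal R,t)-\mathrm{vol}(\mathcal R))\,t^s\frac{dt}t+\frac{\mathrm{vol}(\mathcal R)}s+\int_1^\infty\Sigma(\mathcal R,t)\,t^s\frac{dt}t.$$
Both sides continue to $\mathrm{Re}(s)>-\frac16$. Put $s=-\frac2d$, and use $\frac1s=-\int_1^\infty t^s\frac{dt}t$. $\square$

From now on $X$ is large and $\lambda=X^{\frac1{2d-2}}$.

**Proposition (5.3)** *Let $z\in\mathcal F$ and $T\ge1$. Suppose that $W=\lambda T^{-2}y^{1-\frac d2}\ge\lambda^{\frac1d}$. The number of generic $f$ with $F(f)\ne0$ and $g_zf\in\lambda\mathcal R_T$ is*
$$\lambda^{d+1}\Sigma(\mathcal R_T,y^{\frac d2}/\lambda)+O(\lambda^{d+1}W^{-\frac12}\log\lambda).$$

*Proof.* Put $E=g_z^{-1}\lambda\mathcal R_T$. A generic form has $x_0\ne0$. The element $g_z$ preserves volume and multiplies $x_0$ by $y^{d/2}$. So the stated main term is $\sum_{a\neq0}\mathrm{vol}_d(E\cap\{x_0=a\})$.

Tile each hyperplane $x_0=a\in\mathbb Z\setminus\{0\}$ by cubes of side $\epsilon W$, where $\epsilon$ is a small constant. By (3.4), $\lambda\mathcal R_T$ is covered by symmetric convex bodies $\mathcal C$ of total volume $\ll\lambda^{d+1}$, each containing a ball of radius $\gg\lambda T^{-2}$.

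If $h$ is the difference of two points in a cube, then $x_0(h)=0$. Hence $\|g_zh\|\ll\epsilon Wy^{\frac d2-1}=\epsilon\lambda T^{-2}$. So a cube which meets $g_z^{-1}\mathcal C$ is contained in $2g_z^{-1}\mathcal C$. Since $\Sigma(2g_z^{-1}\mathcal C,1)\le\mathrm{vol}(2\mathcal C)$, only $O(\lambda^{d+1}W^{-d})$ cubes meet $E$.

It remains to show that each of these cubes contributes an error $O(W^{d-\frac12}\log\lambda)$. There are three sources of error.

- By Davenport's lemma [davenport], the number of lattice points of $E$ in the cube is the volume plus $O(W^{d-1})$.
- As $F$ is homogeneous and $a\neq0$, it does not vanish identically on $x_0=a$. So it has $O(W^{d-1})$ integral zeros in the cube.
- For non-generic forms we use the large sieve as in [gallagher]. A proper subgroup of $S_d$ misses a conjugacy class. So for a non-generic form, some cycle type is not the type of a squarefree reduction modulo any prime $p\nmid a$. Each cycle type accounts for $\gg p^d$ residue classes of $(x_1,\dots,x_d)$ if $p\nmid a$ is large. Only $O(\log\lambda)$ primes divide $a$, because $|a|\ll\lambda^2$. Sieving by the primes up to $W^{1/2}$ leaves $O(W^{d-\frac12}\log W)$ forms. $\square$

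Let $A(f)$ be the area of $\{v\in\mathbb R^2\mid|f(v)|\le1\}$. This is $G$-invariant and homogeneous of degree $-\frac2d$. In polar coordinates, $A(f)=\pi\int_K|x_0(kf)|^{-2/d}dk$. Put $U_X=\{f\in U\mid X/2<|\Delta|\le X\}$.

**Proposition (5.4)** *There is $\eta>0$ such that*
$$N(X)-N(X/2)=\mathrm{vol}(\Gamma\backslash U_X)+\frac{\zeta(1-\frac2d)}{d\,\zeta(2)}\int_{\Gamma\backslash U_X}A(f)\,df+O(X^{\kappa_2-\eta}).$$

*Proof.* Let $n(z)$ be the number of admissible $f$ with $g_zf\in\lambda\mathcal R$. By (1.3), the left side is $\frac e{2\omega}\int_{\mathcal F}n(z)\,dz$. Put
$$y_0=\lambda^{\frac2d+\frac1{d^2}},\qquad n_0(z)=\lambda^{d+1}\Sigma(\mathcal R,y^{\frac d2}/\lambda).$$

For $y>y_0$, both $n(z)$ and $n_0(z)$ are $O(\lambda^{d+1})$, by (4.1) and (5.1).

For $y\le y_0$, take $T=(y_0/y)^{5/2}$. Then
$$W=\lambda y_0^{-5}y^{6-\frac d2}\ge\lambda y_0^{1-\frac d2}\ge\lambda^{\frac1d}.$$
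Also $T\ll\lambda^{6/d}$, so $P\le1$ on $\lambda\mathcal R_T$ for large $X$. Hence the forms counted in (5.3) are admissible. By (4.1) with $c'=\frac25$, (5.1) and (5.3),
$$n(z)-n_0(z)\ll\lambda^{d+1}\Big(\frac y{y_0}+W^{-\frac12}\log\lambda\Big)+X^\beta .$$
We have
$$\int_{\mathcal F,\ y\le y_0}W^{-\frac12}dz\ll\lambda^{-\frac12}y_0^{\frac d4-\frac32}\le\lambda^{-\frac{11}{4d}}\le y_0^{-1}.$$
Therefore
$$\int_{\mathcal F}|n(z)-n_0(z)|\,dz\ll\lambda^{d+1}y_0^{-1}\log\lambda+X^\beta.$$
This is within the stated error, since $\lambda^{d+1-2/d}=X^{\kappa_2}$ and $\beta<\kappa_2$.

Next we write
$$\lambda^{-d-1}\int_{\mathcal F}n_0\,dz=\frac\pi3\mathrm{vol}(\mathcal R)+\int_{\mathcal F}\big(\Sigma(\mathcal R,y^{\frac d2}/\lambda)-\mathrm{vol}(\mathcal R)\big)\,dz .$$
In the last integral we replace $\mathcal F$ by the strip $|u|\le\frac12$, $y>0$. By (5.2), the change is
$$\ll\lambda^{-\frac16}\int_0^1y^{\frac d{12}-2}\,dy\ll y_0^{-1}.$$
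We substitute $y=(\lambda t)^{2/d}$ and apply (5.2) again. As $\mathcal R$ is $K$-stable, the integral over the strip is
$$\frac2d\,\zeta\Big(1-\frac2d\Big)\lambda^{-\frac2d}\int_{\mathcal R}|x_0|^{-\frac2d}df=\frac2{\pi d}\,\zeta\Big(1-\frac2d\Big)\lambda^{-\frac2d}\int_{\mathcal R}A(f)\,df .$$
The proposition now follows from (1.4) and homogeneity. $\square$

## §6 A consequence of Vojta's conjecture

In this section we show that Vojta's conjecture bounds $P(f)$.

Let $\overline M_{0,d}$ be the moduli space of stable rational curves with $d$ marked points. It is smooth and projective. Its boundary $E=\sum E_I$ has normal crossings, and the components $E_I$ generate the Picard group [keel]. They are indexed by the partitions $\{I,I^c\}$, and we write them with $2\le|I|\le\frac d2$. The canonical class is $\mathcal K=\sum(k_{|I|}-2)E_I$ [km, Lemma 3.5].

We use the following case of [vojta, Conjecture 2.1].

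**Conjecture (6.1)** *Let $h$ be an ample height on $\overline M_{0,d}$, and let $\epsilon>0$. There is a proper Zariski closed subset $Z$ such that every point $x\notin Z$ of degree at most $d!$ over $\mathbb Q$ satisfies*
$$h_{\mathcal K}(x)+m_\infty(E,x)\le\mathrm d(x)+\epsilon h(x)+O(1).$$
*Here $m_\infty$ is the archimedean proximity function, and $\mathrm d(x)$ is the logarithm of the root discriminant of $\mathbb Q(x)$.*

**Proposition (6.2)** *Assume (6.1), and let $\tau>\frac{d-1}{d-3}$. There are $F$ and $C$ as in §1 such that every generic $f$ with $F(f)\neq0$ satisfies $P(f)\le C|\Delta(f)|^\tau$.*

*Proof.* The ordered roots of $f$ define a point $x\in M_{0,d}$ over the splitting field. By Keel's description of the forgetful maps to $\overline M_{0,4}$, the divisor $E_I$ is cut out by the cross ratios belonging to $i,j\in I$ and $k,l\notin I$. So its local Weil function at a place $w$ is
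$$\Lambda_{I,w}=\max\Big(0,\ \min_{i\ne j\in I,\ k\ne l\notin I}\log\frac{[ik]_w[jl]_w}{[ij]_w[kl]_w}\Big),\qquad[ij]_w=|\det(\xi_i,\xi_j)|_w .$$
At a finite place, this is the length of the edge which separates $I$ from $I^c$ in the tree spanned by the roots. It is 0 if there is no such edge. At an infinite place the same holds up to $O(1)$ for the tree of §3, with edge lengths $\ell_I\log2$. This is because $\delta_{ij}$ is within a bounded factor of the ultrametric of that tree.

Let $\Lambda_m^\infty$ and $\Lambda_m^{\rm f}$ be the normalized sums of $\Lambda_{I,w}$ over $|I|=m$ and over the infinite and finite places respectively. We need three estimates.

First, we apply (3.2) to a $G$-translate of $f$ in $\mathcal B$. This gives
$$\log\Psi(f)=\sum k_m\Lambda_m^\infty+O(1).$$

Second, at a finite place we rescale the root vectors to be primitive. Then $-\log|\Delta|_w\ge-\sum_{i\ne j}\log[ij]_w$. Each point of the edge belonging to $I$ is a disc which contains at least two roots. So this edge contributes at least $2\Lambda_{I,w}$ to the last sum. Hence
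$$\sum\Lambda_m^{\rm f}\le\tfrac12\log|\Delta|.$$

Third, the discriminant of the degree $d$ field of $f$ divides $\Delta(f)$ [bm]. A prime $p>d$ with ramification index $e_p$ in the splitting field contributes $(1-1/e_p)\log p$ to its logarithmic root discriminant. If $p$ divides $\Delta$ exactly once, then $e_p\le2$. The primes $p\le d$ contribute $O(1)$. Hence
$$\mathrm d(x)\le\tfrac12\log|\Delta|+O(1).$$

For $x\notin Z$, (6.1) says that
$$\sum(k_m-1)\Lambda_m^\infty+\sum(k_m-2)\Lambda_m^{\rm f}\le\mathrm d(x)+\epsilon h(x)+O(1).$$
We have $k_m-1\ge ck_m$ and $k_m-2\ge-\frac2{d-1}$. Since the $E_I$ generate the Picard group, $h(x)\ll1+\log\Psi+\log|\Delta|$. Therefore
$$(c-O(\epsilon))\log\Psi\le(\kappa_1+O(\epsilon))\log|\Delta|+O(1).$$
Now $\frac{\kappa_1}c-\frac1{d-1}=\frac{d-1}{d-3}$. So for small $\epsilon$ we get $P\ll|\Delta|^\tau$.

Finally, choose a non-zero regular function on the affine variety $M_{0,d}$ which vanishes on $Z\cap M_{0,d}$. The product of its $S_d$-translates has the form $F/\Delta^n$, with $F$ a homogeneous invariant. If $F(f)\ne0$, then $x\notin Z$. $\square$

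## §7 The main statement

Let $\mathcal D$ be a fundamental domain for $\Gamma$ in $\{f\in U\mid|\Delta(f)|\le1\}$. We define
$$c_1=\mathrm{vol}(\mathcal D),\qquad c_2=\frac{\zeta(1-\frac2d)}{d\,\zeta(2)}\int_{\mathcal D}A(f)\,df .$$
By (1.4) and homogeneity, $c_1$ is finite by (3.4), and $c_2$ is finite for $d\ge26$ by (5.2). Clearly $c_1>0$, and $c_2<0$ because $\zeta$ is negative on $(0,1)$.

**Theorem (7.1)** *Let $d\ge26$.*

*(1) We have $\tau_2>\frac{d-1}{d-3}$. For any $0\le\tau<\tau_2$ and any $U,F,C$, there is $\eta>0$ such that*
$$N(X)=c_1X^{\frac12+\frac1{d-1}}+c_2X^{\frac12+\frac1d}+O\big(X^{\frac12+\frac1d-\eta}\big).$$

*(2) Assume Vojta's conjecture (6.1). There is a non-zero invariant $F$ such that the same formula holds for the number of all classes of generic forms $f\in U$ with $F(f)\ne0$ and $|\Delta(f)|\le X$.*

*Proof.* Since $\mu\ge\frac{d(d-4)}8$, the inequality $\tau_2>\frac{d-1}{d-3}$ follows from
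$$\frac{(d-2)(d-3)(d-4)}{d(d-1)}-\frac{64(d-3)}{d^2}>16 .$$
The left side exceeds $16.5$ at $d=26$, and it increases with $d$.

The formula in (1) is the sum of (5.4) over $X,X/2,X/4,\dots$. For (2), choose $\tau$ with $\frac{d-1}{d-3}<\tau<\tau_2$, and apply (1) with the $F$ and $C$ of (6.2). $\square$

By partial summation, the Dirichlet series $\sum|\Delta(f)|^{-s}$ over the classes in (7.1) continues meromorphically to $\mathrm{Re}(s)>\kappa_2-\eta$. Its only poles there are simple poles at $\frac{d+1}{2d-2}$ and $\frac{d+1-2/d}{2d-2}$.

The leading term needs much less. We say that a set $\mathcal S\subset V_{\mathbb Z}$ has *density* $\rho$ if $\lambda^{-d-1}\#(\mathcal S\cap\lambda E)\to\rho\,\mathrm{vol}(E)$ as $\lambda\to\infty$, for every bounded Jordan measurable $E$.

**Theorem (7.2)** *Let $d\ge4$ and $0\le\tau<\tau_1$. Let $\mathcal S$ be a $\Gamma$-stable set of primitive forms of density $\rho$. The number of classes of admissible $f\in\mathcal S$ with $|\Delta(f)|\le X$ is*
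$$(\rho\,c_1+o(1))\,X^{\frac12+\frac1{d-1}}.$$

*Proof.* Define $\mathcal R$, $\mathcal R_T$ and $\lambda$ as in §5. Let $n(z)$ be the number of admissible $f\in\mathcal S$ with $g_zf\in\lambda\mathcal R$.

Fix $z$ and $T$. The non-generic forms and the zeros of $F$ have density 0, and $P\le1$ on $\lambda\mathcal R_T$ for large $\lambda$. So the forms with $\Psi<T$ contribute $(\rho\,\mathrm{vol}(\mathcal R_T)+o(1))\lambda^{d+1}$ to $n(z)$. By (4.1), the others contribute $O(\lambda^{d+1}T^{-c/2}+X^\beta)$, uniformly in $z$.

Hence $\lambda^{-d-1}n(z)$ is uniformly bounded and tends to $\rho\,\mathrm{vol}(\mathcal R)$. We apply dominated convergence in (1.3), use (1.4), and sum over dyadic ranges. $\square$

For the set of all primitive forms, $\rho=1/\zeta(d+1)$. Bhargava–Shankar–Wang [bsw, Theorem 2] proved that the forms whose associated ring is a maximal order have density $1/(\zeta(2)\zeta(3))$ in cubes. This number is the product of the local densities. So the set is approximated by sets defined by congruences, and it has the same density in our sense. Theorem (7.2) therefore counts by discriminant the classes of admissible forms which define rings of integers, as the Davenport–Heilbronn theorem does for $d=3$.

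We end by comparing our ranges with Vojta's exponent $\frac{d-1}{d-3}$.

(1) For $d=4,5,6$, we have $\tau_1=\frac23,\frac{83}{100},\frac{41}{45}$, and Vojta's exponents are $3,2,\frac53$.

(2) For $d=25$, we have $\tau_1=1.0945\ldots>\frac{12}{11}$. So (6.1) gives the leading term for primitive generic forms outside a hypersurface.

(3) For $d=26$, we have $\tau_2=1.0904\ldots>\frac{25}{23}$.

(4) As $d\to\infty$, both $\tau_1$ and $\tau_2$ tend to $\frac98$, while Vojta's exponent tends to 1.
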